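\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Cont{{\rm Cont}}

\begin{document}
\title{Tight contact three-manifolds that are not orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct contractible positive loops of contactomorphisms on infinitely many closed aspherical tight contact $3$-manifolds. These manifolds are therefore not orderable in the sense of Eliashberg and Polterovich. The tight examples previously known in dimension three were the standard $S^3$ and $S^1\times S^2$. For every $g\geq 1$, our examples include virtually overtwisted tight structures on the circle bundles of Euler number $2g$ and $2g+1$ over a surface of genus $g$. The proof compares two properties of the loop that rotates the fibers. Some power of it is homotopic to a positive loop, while every power of it is a product of three isotopies, each supported in a standard neighborhood of a Legendrian knot.
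\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Let $(M,\xi)$ be a closed connected co-oriented contact manifold, and let $G=\widetilde{\Cont}_0(M,\xi)$ be the universal cover of the identity component of its contactomorphism group. A contact isotopy is \emph{positive} (respectively \emph{non-negative}) if its contact Hamiltonian is. Following Eliashberg and Polterovich \cite{EP00}, write $a\leq b$ if $a^{-1}b\in G$ is represented by a non-negative isotopy. The manifold is \emph{orderable} if $\leq$ is a partial order. This is the case exactly when there is no contractible positive loop of contactomorphisms. The question of which contact manifolds are orderable goes back to \cite{EP00}; see \cite{Ulj25} for a survey.

Many manifolds are known to be orderable. Among them are standard lens spaces (\cite{EP00}, \cite{GKPS21}), co-sphere bundles (\cite{EKP06}, \cite{CN10}), boundaries of Liouville domains with non-zero symplectic homology (\cite{CCD19}) and hypertight manifolds (\cite{AFM15}, \cite{CCD19}). Non-orderable examples are much scarcer, especially in dimension three. Eliashberg, Kim and Polterovich \cite{EKP06} proved that the standard $S^3$ is one. Hedicke and Shelukhin \cite{HS24} added the standard $S^1\times S^2$, and they expect the same for connected sums of copies of it. More recently, Hedicke \cite{Hed26} found a non-orderable overtwisted sphere.

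All these $3$-manifolds have free fundamental group, and the tight ones bound subcritical Stein domains. This leaves open whether every other closed tight contact $3$-manifold is orderable. We show that the answer is no, even among aspherical manifolds. To our knowledge, no closed aspherical contact manifold of any dimension has been shown to be non-orderable in the literature.

\subsection{The examples} \label{ssec-examples}
Let $\Sigma$ be a compact oriented surface of genus $g\geq 1$ with one boundary component, and write $S^1=\R/\Z$. Let $(\hat\Sigma,\lambda)$ be a Liouville completion of $\Sigma$, with end $[1,\infty)\times S^1$ on which $\lambda=s\,dy$. Consider the contact manifold
\[ Y=\hat\Sigma\times S^1, \qquad \alpha=d\theta+\lambda, \]
where $\theta$ is the coordinate on the last factor. In the coordinate $u=\arctan s$, the contact structure on the end of $Y$ is
\begin{equation} \label{toric}
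\ker(\cos u\,d\theta+\sin u\,dy), \qquad \pi/4\leq u<\pi/2 .
\end{equation}
Denote by $\ell$ and $f$ the homology classes of the $y$-circle and the $\theta$-circle in a torus $\{u={\rm const}\}$.

\begin{dfn} \label{dfn-M}
Let $r=p/k$ be a positive rational number in lowest terms, and let $u_r\in(\pi/2,\pi)$ satisfy $\tan u_r=-r$. Extend the end of $Y$ to $\pi/4\leq u\leq u_r$ by formula (\ref{toric}). The characteristic foliation of the torus $\{u=u_r\}$ consists of circles in the class
\[ \mu=k\ell+pf. \]
Collapse these circles by a contact cut (\cite{Ler01}). We denote the resulting closed contact manifold by $(M_{g,r},\xi_{g,r})$.
\end{dfn}

The manifold $M_{g,r}$ is Seifert fibered by the $\theta$-circles over a closed surface of genus $g$. It has one exceptional fiber, of order $k$, if $k>1$, and it is the circle bundle of Euler number $r$ if $k=1$. In particular it is aspherical, and $H_1(M_{g,r};\Z)\cong\Z^{2g}\oplus\Z/p$.

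Cutting at $u=\pi/2$ instead gives the open book with page $\Sigma$ and trivial monodromy, which is the standard $\#^{2g}(S^1\times S^2)$. So $\xi_{g,r}$ is the result of \emph{inadmissible transverse $r$-surgery} on the binding of this open book. Conway \cite{Con19} proved that such a surgery on the connected binding of a genus $g\geq1$ open book supporting a tight structure is tight whenever $r>2g-1$; see also \cite{HP13} for $r\geq 2g$. Hence
\begin{equation} \label{tight}
\xi_{g,r} \mbox{ is tight for all } r>2g-1 .
\end{equation}
Our first result is the following.

\begin{theorem} \label{thm-main}
Let $g\geq 1$ and $k\geq 1$ be integers, and let $r=2g-1+\frac1k$. Then the tight contact manifold $(M_{g,r},\xi_{g,r})$ admits a contractible positive loop of contactomorphisms.
\end{theorem}

We prove this in subsection \ref{pf-main}. The manifolds in question are distinguished by their first homology, so we obtain the following.

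\begin{cor}
There are infinitely many pairwise non-homeomorphic closed aspherical $3$-manifolds that carry a tight non-orderable contact structure.
\end{cor}

\begin{remark}
The simplest example, $M_{1,2}$, is a nilmanifold. For integers $r\geq 2g$, the structures $\xi_{g,r}$ are among the virtually overtwisted tight structures on circle bundles studied by Giroux \cite{Gir01} and Honda \cite{Hon00b}. Lisca and Stipsicz \cite{LS04} showed that these are not symplectically fillable. We will not use these facts.
\end{remark}

\begin{remark}
The essential word in Theorem \ref{thm-main} is ``contractible''. Every $M_{g,r}$ also carries a contact form, inducing the opposite orientation, whose Reeb flow rotates the Seifert fibers. That flow is a positive loop. Yet the form has no contractible closed Reeb orbits, so its contact structure is orderable.
\end{remark}

\subsection{A criterion from the powers of a loop}
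Theorem \ref{thm-main} follows from a criterion that holds in every dimension. Fix a contact form $\beta$ on $(M,\xi)$. For $\psi\in\Cont_0(M,\xi)$, define the positive function $c_\psi$ by $\psi^*\beta=c_\psi\beta$.

\begin{dfn}
An open set $O\subset M$ is \emph{shrinkable} if, for every compact $K\subset O$ and every $\ep>0$, there is $\psi\in\Cont_0(M,\xi)$ supported in $O$ with $c_\psi\leq\ep$ on $K$. An element of $G$ is \emph{elementary} if it is represented by an isotopy with compact support in a shrinkable set.
\end{dfn}

These notions do not depend on $\beta$. The basic example of a shrinkable set is the interior of a standard neighborhood of a Legendrian knot (Lemma \ref{lem-solid}).

\begin{theorem} \label{thm-criterion}
Let $\gamma\in G$ be the class of a loop of contactomorphisms with Hamiltonian $h_t$. Assume the following.
\begin{itemize}
\item[(a)] There is a shrinkable set $O$, not dense in $M$, such that $h_t>0$ on $M\setminus O$ for all $t$.
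\item[(b)] There is $d\in\N$ such that every power $\gamma^N$, $N\geq 1$, is a product of $d$ elementary elements.
\end{itemize}
Then $(M,\xi)$ is not orderable.
\end{theorem}

The proof is given in subsection \ref{pf-criterion}. In the language of \cite{EP00}, condition (a) makes $\gamma$ a dominant, while condition (b) forces its growth relative to itself to vanish.

\begin{remark}
Theorem \ref{thm-criterion} builds on several known ideas. Fraser, Polterovich and Rosen \cite{FPR18} used the centrality of a periodic Reeb flow to get a conjugation-invariant norm from the order; see \cite[Remark 2.2]{RZ21} for arbitrary positive loops. Courte and Massot \cite{CM18} bounded such norms by fragmentation. Zapolsky observed that these two results together imply non-orderability of certain prequantizations (see the introduction of \cite{HS24}). Making a Hamiltonian small by a contact contraction is central to \cite{EKP06} and \cite{HS24}. The main new ingredient of this paper is the next proposition.
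\end{remark}

On $M=M_{g,r}$, translation in $\theta$ is a circle action $\rho_t$ by contactomorphisms. Denote by $\rho\in G$ the class of this loop. Its Hamiltonian is positive exactly on $Y$. It vanishes on the torus $P=\{u=\pi/2\}$, whose fibers are Legendrian, and it is negative beyond $P$.

\begin{prop} \label{prop-three}
Let $r>2g-1$, and let $F\subset P$ be a fiber. There is an open set $Y^+\supset Y\cup F$ with the following property. For every compact $C\subset Y^+$ and every $N\geq 1$, one can write
\[ \rho^N=a_1a_2b, \]
where $a_1,a_2$ are elementary and $b$ is represented by an isotopy with compact support in $M\setminus C$.
\end{prop}

This is proved in subsection \ref{pf-three}.

\subsection{Circle bundles of larger Euler number}
Following Uljarevi\'c \cite{Ulj26}, call a compact set \emph{immaterial} if there is a contractible loop of contactomorphisms whose Hamiltonian is positive on that set at all times. For circle bundles, our method reduces orderability to a question about a single Legendrian knot.

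\begin{theorem} \label{thm-fiber}
Let $g\geq 1$, let $r\geq 2g$ be an integer, and let $F\subset P$ be a Legendrian fiber of $(M_{g,r},\xi_{g,r})$.
\begin{itemize}
\item[(1)] The manifold is non-orderable if and only if $F$ is immaterial.
\item[(2)] If $r=2g+1$, then $F$ is immaterial. Hence the tight contact manifold $(M_{g,2g+1},\xi_{g,2g+1})$ is not orderable.
\end{itemize}
\end{theorem}

The proof occupies subsection \ref{pf-fiber}.

\medskip

\noindent{\bf Discussion.} In genus zero, the Euler numbers $2g$, $2g+1$ and $2g+2$ correspond to the standard $S^1\times S^2$, $S^3$ and $\R P^3$. Our theorems thus cover the higher genus analogues of both known tight examples. We do not know whether $\xi_{g,r}$ is orderable for $g\geq1$ and integers $r\geq 2g+2$. Our argument needs a circle action, so it says nothing about hyperbolic manifolds, and it does not classify the orderable contact $3$-manifolds.

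\section{Proofs}
We use convex surface theory as developed in \cite{Gir91} and \cite[Section 3]{Hon00a}, namely convex perturbation, Giroux flexibility, Legendrian realization and edge-rounding. Isotopies may be piecewise smooth in time. This changes neither the relation $\leq$ nor the notion of orderability, because a non-negative path can be reparametrized to be smooth and the corners of a positive loop can be rounded.

\subsection{Proof of Theorem \ref{thm-criterion}} \label{pf-criterion}
We begin with some standard formulas. The Hamiltonian $H_t$ of a contact isotopy $a_t$ is defined by $H_t\circ a_t=\beta(\partial_ta_t)$. Put $\psi_*H=(c_\psi H)\circ\psi^{-1}$. If $a_t$ and $b_t$ have Hamiltonians $H_t$ and $H'_t$, then the isotopies $\psi a_t\psi^{-1}$, $a_tb_t$ and $a_t^{-1}b_t$ have Hamiltonians
\begin{equation} \label{ham}
\psi_*H_t, \qquad H_t+(a_t)_*H'_t, \qquad (a_t^{-1})_*(H'_t-H_t),
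\end{equation}
respectively. Call an element of $G$ \emph{positive} if it is represented by a positive isotopy. Formulas (\ref{ham}) give the following facts.
\begin{itemize}
\item The relation $\leq$ is transitive and bi-invariant.
\item If $H_t\leq H'_t$ for all $t$, then $a\leq b$.
\item If $a$ is positive and $a\leq b$, then $b$ is positive.
\end{itemize}
The class of a loop is central in $G$. The manifold is non-orderable exactly when $1\in G$ is positive.

\begin{proof}[Proof of Theorem \ref{thm-criterion}]
\emph{Step 1: some power of $\gamma$ is positive.} Choose a smooth function $\eta\geq0$, not identically zero and supported in $M\setminus\overline O$, with $\eta\leq h_t$ on $M\setminus O$ for all $t$. For $0<\delta\leq 1$, let $e^\delta_t$ be the flow of the Hamiltonian $\delta\eta-\delta^2$, and let $e^\delta\in G$ be its class at time one. We claim that
\begin{equation} \label{lower}
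e^\delta\leq\gamma .
\end{equation}
The set $K$ of points at which $h_t\leq0$ for some $t$ is a compact subset of $O$. Choose $\psi$ supported in $O$ with $c_\psi|h_t|\leq\delta^2$ on $K$. Then $\psi_*h_t\geq-\delta^2$ everywhere, and $\psi_*h_t=h_t$ outside $O$. Thus $\psi_*h_t\geq\delta\eta-\delta^2$. Since $\gamma$ is central, $\psi_*h_t$ also generates $\gamma$, and (\ref{lower}) follows.

Next we spread the positivity of $\eta$ over $M$, as in \cite[Section 2.1]{EP00}. The group $\Cont_0(M,\xi)$ acts transitively, so it contains elements $w_1,\dots,w_m$ with $\sum_i(w_i)_*\eta>0$ everywhere. For $t\in[0,1]$, the maps $e^\delta_t$ are $O(\delta)$-close to the identity in $C^1$. By (\ref{ham}), the Hamiltonian of the isotopy $\prod_i w_ie^\delta_tw_i^{-1}$ is therefore
\[ \delta\sum_{i=1}^m(w_i)_*\eta+O(\delta^2). \]
This is positive for small $\delta$. By (\ref{lower}) and centrality,
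\[ \prod_{i=1}^m w_ie^\delta w_i^{-1}\ \leq\ \prod_{i=1}^m w_i\gamma w_i^{-1}=\gamma^m . \]
So $\tau:=\gamma^m$ is positive and central.

\emph{Step 2: every elementary element $a$ satisfies $a\leq\tau$.} The element $\tau$ is generated by a Hamiltonian bounded below by some $\ep>0$. Let $H_t$ generate $a$ and have compact support in a shrinkable set. Choose $\psi$ with $c_\psi|H_t|\leq\ep$ on that support. Then $\psi_*H_t\leq\ep$, so $\psi a\psi^{-1}\leq\tau$. Conjugating back gives $a\leq\psi^{-1}\tau\psi=\tau$.

\emph{Step 3: conclusion.} By (b), $\tau^{d+1}$ is a product of $d$ elementary elements. Step 2 gives $\tau^{d+1}\leq\tau^d$, that is, $\tau\leq1$. Since $\tau$ is positive, so is $1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-three}} \label{pf-three}
From now on $M=M_{g,r}$ with $r>2g-1$, so $M$ is tight by (\ref{tight}). We take $\beta$ invariant under $\rho_t$. The Hamiltonian of $\rho_t$ is then the invariant function $h=\beta(\partial_\theta)$. Let $\pi:M\to S$ be the projection to the orbit space, which is a closed surface of genus $g$ containing $\hat\Sigma$. Viewed as a function on $S$, $h$ vanishes transversally along the circle $\Gamma=\pi(P)$.

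We first describe the shrinkable sets that we need.

\begin{lemma} \label{lem-solid}
Let $W\subset M$ be a solid torus whose boundary is convex with two longitudinal dividing curves. Then the interior $W^\circ$ is shrinkable.
\end{lemma}

\begin{proof}
Give $J^1(\R/2\pi\Z)$ the coordinates $(q,v,z)$ and the contact form $dz-v\,dq$. The contact vector field $v\partial_v+z\partial_z$ shows that $W_0=\{v^2+z^2\leq1\}$ has convex boundary, divided by the two longitudes $\{z=0\}$.

Let $K\subset W^\circ$ be compact. Push $\partial W$ slightly inward and apply Giroux flexibility. This gives a solid torus $W'\subset W^\circ$ that contains $K$ in its interior and has the same boundary characteristic foliation as $W_0$. A tight structure on the solid torus with this boundary foliation is unique (\cite{Kan97}, \cite[Proposition 4.3]{Hon00a}). So we may identify $W'$ with $W_0$.

Choose $c<1$ with $K\subset\{v^2+z^2\leq c\}$. Cut off the Hamiltonian $-z$ between this set and $\partial W_0$. The resulting flow is supported in $W^\circ$. On $K$ it is $(q,v,z)\mapsto(q,e^{-t}v,e^{-t}z)$ for $t\geq0$, which multiplies $dz-v\,dq$ by $e^{-t}$. This form and $\beta$ are comparable on the compact set $W_0$, so the lemma follows.
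\end{proof}

\begin{lemma} \label{lem-disc}
Let $\Delta\subset S$ be a closed disc over which $\pi$ has no exceptional fiber, and suppose that $\partial\Delta$ meets $\Gamma$ transversally in exactly two points. Then $\pi^{-1}(\Delta^\circ)$ is shrinkable.
\end{lemma}

\begin{proof}
Trivialize $\pi$ over $\Delta$, with fiber coordinate $\theta$, and let $x$ be a coordinate on $\partial\Delta$. The restriction of $\beta$ to $\pi^{-1}(\partial\Delta)$ has the form $\beta_0=h(x)\,d\theta+j(x)\,dx$, where $h$ has exactly two zeros, both simple. So we can write $h=R\sin\vartheta$, with $R>0$ smooth and $\vartheta:\partial\Delta\to\R/2\pi\Z$ a diffeomorphism. Put $\nu=R\cos\vartheta$. Then
\[ \nu\,d\beta_0+\beta_0\wedge d\nu=(\nu h'-h\nu')\,dx\wedge d\theta=R^2\vartheta'\,dx\wedge d\theta \]
is an area form. By \cite{Gir91}, the torus is convex and is divided by $\{\nu=0\}$. This set consists of two fibers, which are longitudes of $\pi^{-1}(\Delta)$. Now apply Lemma \ref{lem-solid}.
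\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-three}]
Choose $2g$ disjoint properly embedded lines in $\hat\Sigma$ whose complement is an open disc. We take them to be rays $\{y={\rm const}\}$ in the end, avoiding the $y$-coordinate of $F$. Choose a smooth function $\chi:\hat\Sigma\to[0,1]$ with the following properties.
\begin{itemize}
\item It equals $1$ near the lines, and is supported in disjoint open strips around them.
\item In the end it depends only on $y$, and it vanishes for $y$ in an open interval $I$ containing the $y$-coordinate of $F$.
\end{itemize}

Let $X_1$ and $X_2$ be the contact vector fields on $Y$ with $\alpha(X_1)=\chi$ and $\alpha(X_2)=1-\chi$. They are invariant under $\rho_t$, and $X_1+X_2=\partial_\theta$. Hence they commute. In the end of $Y$,
\[ X_1=\chi(y)\,\partial_\theta-\chi'(y)\,\partial_s . \]
So $s$ grows at most linearly along the trajectories of $X_1$ and $X_2$, and both fields are complete on $Y$. Where $y\in I$, we have $X_1=0$ and $X_2=\partial_\theta$. Use these formulas to extend the fields to the open set
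\[ Y^+=Y\cup\{y\in I,\ \pi/4<u<u_r\}. \]
They are still complete and still commute. Their flows therefore satisfy
\begin{equation} \label{split}
\phi^1_t\circ\phi^2_t=\rho_t \quad\mbox{on $Y^+$, for all } t\in\R .
\end{equation}

Now fix $C$ and $N$. Let $C'\subset Y^+$ be a compact neighborhood of $C$, and consider the compact set
\[ K=\bigcup_{t,t'\in[0,N]}\phi^1_t\phi^2_{t'}(C')\subset Y^+ . \]
Multiply the Hamiltonians $\beta(X_1)$ and $\beta(X_2)$ by a function that has compact support in $Y^+$ and equals $1$ near $K$. Denote the resulting contact flows on $M$ by $a_{1,t}$ and $a_{2,t}$. By (\ref{split}), $a_{1,t}a_{2,t}=\rho_t$ on $C'$ for $0\leq t\leq N$. So the isotopy
\[ b_t=(a_{1,t}a_{2,t})^{-1}\rho_t, \qquad 0\leq t\leq N, \]
is the identity on $C'$, and has compact support in $M\setminus C$. Taking classes in $G$ at time $N$ gives $\rho^N=a_1a_2b$.

It remains to check that $a_1$ and $a_2$ are elementary. The support of $a_{1,t}$ projects to a compact subset of the strips. Such a set lies in finitely many disjoint closed discs of $\hat\Sigma$. Join these discs by bands into one disc, and extend it by a further band that ends just beyond $\Gamma$. The result is a disc as in Lemma \ref{lem-disc}.

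The support of $a_{2,t}$ projects to a compact subset of the complement of the lines in $\pi(Y^+)$. This complement is an open disc, and it meets $\Gamma$ in a single properly embedded arc. So each of its compact subsets also lies in the interior of a disc as in Lemma \ref{lem-disc}.
\end{proof}

\begin{remark}
The discs in this proof depend on $N$, and so do the contactomorphisms that shrink them. This does no harm, because the bound in Step 2 of subsection \ref{pf-criterion} is invariant under conjugation.
\end{remark}

\subsection{Proof of Theorem \ref{thm-main}} \label{pf-main}
The number $2g-1$ enters through the following lemma, which we prove in the Appendix.

\begin{lemma} \label{lem-torus}
There is a convex torus $T\subset Y$, isotopic in $Y$ to $\{s=1\}$, with two dividing curves, each in the class $\pm(\ell+(2g-1)f)$.
\end{lemma}

The torus $T$ bounds a solid torus $V\subset M$ with meridian $\mu$, and $V^\circ$ contains $M\setminus Y$.

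\begin{proof}[Proof of Theorem \ref{thm-main}]
For $r=2g-1+\frac1k$ we have
\[ \mu=k\big(\ell+(2g-1)f\big)+f . \]
So $\mu$ has intersection number $\pm1$ with each dividing curve of $T$. These curves are therefore longitudes of $V$, and $V^\circ$ is shrinkable by Lemma \ref{lem-solid}.

We apply Theorem \ref{thm-criterion} with $\gamma=\rho$ and $O=V^\circ$. The set $C=M\setminus V^\circ$ is a compact subset of $Y$ with non-empty interior, and $h>0$ on it. This is condition (a). Apply Proposition \ref{prop-three} to $C$. The factor $b$ is supported in $V^\circ$, so it is elementary too. This is condition (b), with $d=3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-fiber}} \label{pf-fiber}
In this subsection $r$ is an integer. So $\pi:M\to S$ is a principal circle bundle and $\mu=\ell+rf$. Part (2) rests on two lemmas.

\begin{lemma} \label{lem-displace}
If $F$ is Legendrian isotopic to a knot disjoint from $P$, then $F$ is immaterial.
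\end{lemma}

\begin{proof}
Let $\mathcal P\subset G$ be the set of elements generated by a Hamiltonian that is positive on $F$ at all times. We must show that $1\in\mathcal P$. Concatenation of isotopies shows that $\mathcal P$ is a semigroup. By (\ref{ham}), it is invariant under conjugation by contactomorphisms preserving $F$. It is also invariant under left multiplication by elements generated by Hamiltonians that vanish near $F$.

By isotopy extension, there is $w\in G$ with $w(F)\cap P=\emptyset$. Let $\kappa$ be a cut-off function that equals $1$ near $P$ and is supported in a thin neighborhood of $P$ disjoint from $w(F)$. Let $\sigma\in G$ be generated by $\kappa\,\beta(\partial_y)$. Near $P$ this isotopy is one full rotation in $y$. So $\sigma\in\mathcal P$ and $\sigma(F)=F$. Moreover, $w^{-1}\sigma w$ is generated by an autonomous Hamiltonian that vanishes near $F$.

We claim that for every $a\in G$, the elements $a\sigma^j$ and $\sigma^ja$ lie in $\mathcal P$ for all large $j$. Cut an isotopy representing $a$ into $j$ equal time intervals, so that $a=a_1\cdots a_j$. For large $j$, each $a_i$ is generated by a Hamiltonian so $C^\infty$-small that $a_i\sigma\in\mathcal P$. Then
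\[ a\sigma^j=\prod_{i=1}^j\sigma^{-(i-1)}(a_i\sigma)\sigma^{i-1}\in\mathcal P . \]
Conjugating by $\sigma^j$ gives $\sigma^ja\in\mathcal P$, which proves the claim.

Applying the claim to $w$ and $w^{-1}$, we get for large $j$
\[ 1=(\sigma^jw)\,(w^{-1}\sigma w)^{-2j}\,(w^{-1}\sigma^j)\in\mathcal P . \qedhere \]
\end{proof}

\begin{lemma} \label{lem-ruling}
If $r=2g+1$, then $F$ is Legendrian isotopic to a knot in $Y$.
\end{lemma}

\begin{proof}
The knot $F$ is a core of the solid torus $V$. Its contact framing is given by $P$, that is, by the longitude $f$. The manifold is oriented by $du\wedge dy\wedge d\theta$, and $-\partial_u$ points away from the core of $V$. So the positive meridian for the longitude $f$ is $-\mu$. Define the slope of the class $af-b\mu$ to be $b/a$. The contact framing of $F$ has slope $0$. The dividing curves of $T=\partial V$ lie in the class $\pm(2f-\mu)$, of slope $\frac12$.

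Take a standard neighborhood $W=\{v^2+z^2\leq\ep^2\}\subset J^1(\R/2\pi\Z)$ of $F$ inside $V^\circ$. The $1$-jet $F_0$ of $\ep\sin q$ is a Legendrian curve on $\partial W$, and it is Legendrian isotopic to $F$. Its front crosses that of $F$ twice, both times positively, so it has slope $1$. By Giroux flexibility, after a small isotopy of $T$ inside $Y$, there is also a Legendrian ruling curve $F_1\subset T$ of slope $1$.

Each $F_i$ meets the dividing set of its torus in two points, so it has twisting $-1$ relative to that torus. Hence $F_0$ and $F_1$ bound a convex annulus $A\subset V\setminus W^\circ$ whose dividing set has two endpoints on each boundary component.

Suppose that the two dividing arcs of $A$ are boundary-parallel. Then some core curve of $A$ is disjoint from the dividing set and non-isolating. Legendrian realization turns it into a Legendrian core of $V$ whose contact framing has slope $1$. Its standard neighborhood is bounded by a convex torus parallel to $T$, with dividing slope $1$. But in a tight solid torus with convex boundary, the dividing slope of a convex torus parallel to the boundary is at most that of the boundary. Otherwise the layer between them would contain a convex torus with meridional dividing curves (\cite[Section 4]{Hon00a}), and hence the solid torus would contain an overtwisted disc. As $1>\frac12$, this is a contradiction.

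So the dividing set of $A$ consists of two arcs running from $F_0$ to $F_1$. By Giroux flexibility, $A$ can be isotoped relative to its boundary so that it is ruled by closed Legendrian curves parallel to $F_0$ and $F_1$, as in \cite{EH01}. These curves form a Legendrian isotopy from $F_0$ to $F_1\subset Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fiber}]
(1) In a non-orderable manifold every compact set is immaterial. Conversely, let $\zeta_t$ be a contractible loop whose Hamiltonian $Z_t$ is positive on $F$.

Let $E\subset S$ be the union of a spine of $\Sigma$ and an arc that joins it to $\pi(F)$. We take the arc to lie in $\hat\Sigma$ except for this endpoint, where it is transverse to $\Gamma$. On the invariant compact set $\pi^{-1}(E)$ we have $h\geq0$, with equality only on $F$. The loop $\rho_{nt}\zeta_t$ represents $\rho^n$ and has Hamiltonian
\[ nh+Z_t\circ\rho_{-nt}. \]
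The second term is bounded uniformly in $n$, and it is positive on a fixed invariant neighborhood of $F$. So for large $n$ the sum is positive on $\pi^{-1}(E)$ at all times. Fix such an $n$.

Choose a closed regular neighborhood $E'$ of $E$ so thin that the sum is still positive on $C=\pi^{-1}(E')$, and that $C\subset Y^+$. We may arrange that $\partial E'$ meets $\Gamma$ transversally in two points. The closure $\Delta$ of $S\setminus E'$ is a disc, so $O=M\setminus C=\pi^{-1}(\Delta^\circ)$ is shrinkable by Lemma \ref{lem-disc}. Thus condition (a) of Theorem \ref{thm-criterion} holds for $\gamma=\rho^n$. Proposition \ref{prop-three} gives condition (b) with $d=3$. Hence $M$ is not orderable.

(2) Since $Y$ is disjoint from $P$, this follows from Lemmas \ref{lem-displace} and \ref{lem-ruling}, together with (1).
\end{proof}

\section{Appendix}
Here we prove Lemma \ref{lem-torus}. The argument is an edge-rounding computation of the kind Honda uses for circle bundles in \cite{Hon00b}. We include it to fix the signs.

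\begin{proof}[Proof of Lemma \ref{lem-torus}]
\emph{Step 1: no Legendrian knot in $Y$ that is smoothly isotopic to a fiber has twisting $0$ relative to the product framing.} Such a knot lifts, together with its isotopy to a fiber, to $D'\times S^1$ for some compact disc $D'$ in the universal cover of $\hat\Sigma$. By Moser's theorem and a gauge transformation, $D'\times S^1$ has a fiber-preserving contact embedding into $(\R^2\times S^1,\ker(d\theta+\lambda_{\rm std}))$. The latter is the complement of a Hopf circle in the standard $S^3$. There the fibers are unknots, and the product framing is their Seifert framing. We would obtain a Legendrian unknot with Thurston--Bennequin invariant $0$, contradicting Bennequin's inequality \cite{Ben83}.

\emph{Step 2: construction of $T$.} Choose a closed disc $D\subset\hat\Sigma$ with $\int_Dd\lambda=1$. The characteristic foliation of $\partial D\times S^1$ is linear, with closed leaves in the class $[\partial D]-f$. After a small isotopy, we obtain a solid torus $N_0$ with convex boundary in standard form. It has two dividing curves in the class $[\partial D]-f$, and Legendrian rulings in the class $f$. Each ruling has twisting $-1$.

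Choose disjoint arcs $c_1,\dots,c_{2g}$ outside $D$, with endpoints on $\partial D$, such that a regular neighborhood of $D\cup\bigcup c_i$ is isotopic to $\Sigma$. Take disjoint convex annuli $A_i\subset Y\setminus N_0^\circ$ that are isotopic to $c_i\times S^1$ and bounded by rulings. The dividing set of $A_i$ has two endpoints on each boundary component. If its two arcs were boundary-parallel, Legendrian realization of a core curve of $A_i$ would contradict Step 1. So both arcs cross the annulus. By tightness there are no other dividing curves.

Let $N$ be the union of $N_0$ with thin neighborhoods of the $A_i$, and let $T$ be its boundary with the edges rounded. Then $T$ is convex and isotopic to $\{s=1\}$. It is a cyclic union of $4g$ annuli from $\partial N_0$ and $4g$ parallel copies of the $A_i$, joined along $8g$ edges. Each piece is crossed by two dividing arcs. A convex torus has an even number of essential dividing curves. So $T$ has exactly two, and each lies in a class $\ell+mf$ when oriented in the direction of $\ell$.

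\emph{Step 3: computation of $m$.} The edge-rounding lemma (\cite[Lemma 3.11]{Hon00a}) uses the following model near each boundary circle of $A_i$. There are positively oriented coordinates $(x_1,x_2,\theta')$, with $\theta'\in S^1$ running along the ruling in the direction of $f$, in which
\[ \xi=\ker\big(\cos(2\pi\theta')\,dx_1-\sin(2\pi\theta')\,dx_2\big). \]
The surfaces are vertical over perpendicular segments of the plane, and an edge is rounded by rounding the corner in the plane. Over a plane curve, the dividing set consists of the points at which $\xi$ projects onto the normal line of the curve. Since $\xi$ projects onto the line spanned by $(\sin2\pi\theta',\cos2\pi\theta')$, a right turn of the curve through the angle $\pi/2$ increases $\theta'$ by $\frac14$ along the dividing set.

Choose a map $Y\to S^1$ that is homotopic to $\theta$ and agrees with $\theta'$ in these models. Then $m$ is its total variation, counted with sign and averaged over the two dividing curves of $T$. There are three contributions.
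\begin{itemize}
\item The pieces of $\partial N_0$ together contribute $-1$.
\item The two copies of each $A_i$ are traversed in opposite directions, so their contributions cancel.
\item In the direction of $\ell$ the region $N$ lies on the left, and all $8g$ edges are re-entrant corners of $N$. So each edge is a right turn and contributes $\frac14$.
\end{itemize}
Therefore $m=-1+8g\cdot\frac14=2g-1$.
\end{proof}

\end{document}
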